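\documentclass[12pt]{amsart}
\usepackage{a4wide}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,mathtools,enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{mainth}{Theorem}
\renewcommand{\themainth}{\Alph{mainth}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\e}{\varepsilon}
\newcommand{\p}{\varphi}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\PFA}{\textsf{PFA}}
\newcommand{\bone}{\mathbf{1}}
\newcommand{\cut}{\mathord{\upharpoonright}}
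\newcommand{\nn}[1]{{\vert\kern-0.25ex\vert\kern-0.25ex\vert #1\vert\kern-0.25ex\vert\kern-0.25ex\vert}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Span}{span}
\renewcommand\qedsymbol{$\blacksquare$}

\begin{document}
\title[Renormings in density $\omega_1$]{Locally uniformly rotund norms\\on Banach spaces of density $\omega_1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the question whether ZFC provides a Banach space of density $\omega_1$ with no equivalent locally uniformly rotund (LUR) norm. Such spaces exist under the Continuum Hypothesis and in some models of its negation. We prove that, under the Proper Forcing Axiom, every Banach space of density $\omega_1$ has an LUR renorming and a bounded linear injection into $c_0(\omega_1)$. The main tool is a ZFC construction that extends the total mass of a measure on $\omega_1$ to arbitrary dual spaces. Measures of total mass zero also appear in the argument by which Russo and Somaglia proved that no space with a norming Markushevich basis contains $C([0,\omega_1])$. Under the same axiom, $C(K)$ has a $C^\infty$-smooth norm for every scattered compact $K$ of weight $\omega_1$. In contrast, we construct in ZFC a separable scattered compact $K$ such that $C(K)$ has no G\^ateaux smooth norm, which answers a question of Liu, Shen, and Smith.
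\end{abstract}
\maketitle

\section{Introduction}
A norm on a Banach space $X$ is \emph{rotund} if its unit sphere contains no segment. It is \emph{locally uniformly rotund} (LUR) if $x_m\to x$ whenever
$$2\|x\|^2+2\|x_m\|^2-\|x+x_m\|^2\to 0.$$
Deciding which spaces have an equivalent norm of either kind is a basic task of renorming theory, \cite{DGZ, MOTV}. All separable spaces have an LUR renorming and, by Troyanski's theorem \cite{Tro}, so do all weakly compactly generated ones. On the other hand, $\ell_\infty$ has no LUR renorming \cite[Theorem II.7.10]{DGZ}, while $\ell_\infty/c_0$ \cite{Bourgain} and some spaces of continuous functions on trees \cite{HayTrees} do not even have a rotund one. These counterexamples all have density at least $\cc$.

For the first uncountable density the picture is incomplete. Under the Continuum Hypothesis, $\ell_\infty$ and $\ell_\infty/c_0$ have density $\omega_1$. Denying that hypothesis does not remove the counterexamples: Manev, Sobota, and Zdomskyy \cite{MSZ} recently found a model of $\omega_1<\cc$ with a $C(K)$ space of density $\omega_1$ that has no weakly midpoint LUR renorming, hence no LUR one. In the positive direction, Todor\v{c}evi\'c \cite{TodBio} proved, from consequences of the Proper Forcing Axiom (\PFA), that every Banach space of density $\omega_1$ has an operator into $c_0(\omega_1)$ with non-separable range and an uncountable biorthogonal system. Ba\v{c}\'ak and H\'ajek \cite{BH} showed under Martin's Maximum that Asplund spaces of density $\omega_1$ can be renormed to have the Mazur intersection property. An operator with non-separable range may have a large kernel, so these results do not give a rotund norm. As far as we know, both versions of the following problem have remained open.

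\begin{problem}\label{pb: main} Is there, in ZFC, a Banach space of density $\omega_1$ with no equivalent LUR norm? Is there one with no equivalent rotund norm?
\end{problem}

Our main result answers both questions in the negative.

\begin{mainth}[\PFA]\label{mth: LUR} Every Banach space $X$ of density at most $\omega_1$ admits an equivalent LUR norm and an injective bounded linear operator into $c_0(\omega_1)$. If $X=C(K)$, the LUR norm can be chosen pointwise lower semicontinuous.
\end{mainth}

Thus the existence of the spaces in Problem \ref{pb: main} is independent of ZFC, granted the consistency of \PFA, which follows from that of a supercompact cardinal. Since \PFA{} implies $\cc=\omega_2$, the bound on the density is optimal.

The proof shares some features with the argument of Russo and Somaglia \cite[Section 3]{RS}, who extended a result of Alexandrov and Plichko \cite{AP} by showing that no space with a norming Markushevich basis contains $C([0,\omega_1])$. In a $w^*$-null family of measures on $\omega_1$, all but countably many have total mass zero, and a closing-off argument gives ordinals that none of their supports crosses. When such measures act on a staircase function with its steps at those ordinals, they register the single steps but not the total height. In \cite{RS} this is an obstruction. For an LUR norm, however, it is enough to detect the steps, and we do so in an arbitrary Banach space.

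We close off by means of a countable elementary submodel, and in Section \ref{sec: mass} we attach to it a projection on $X^*$ that plays the part of the total mass. In Section \ref{sec: PFA} we show that, under \PFA, functionals of mass zero can be assembled into $w^*$-null families. The outcome is the following selection theorem.

\begin{mainth}[\PFA]\label{mth: null} Let $X$ be a Banach space of density at most $\omega_1$, let $(I,\prec)$ be a linearly ordered set with $|I|\leq\omega_1$, and let $(\p_i)_{i\in I}$ be a bounded family in $X^*$. Then there are functionals
$$z_i\in \overline{\{0\}\cup\{\p_k\colon k\prec i\}}^{\,w^*}\qquad (i\in I)$$
and a partition $I=\bigcup_{n\in\omega}I_n$ such that each family $(\p_i-z_i)_{i\in I_n}$ is $w^*$-null.
\end{mainth}

The use of differences of functionals to get a $w^*$-null family goes back to \cite{TodBio}, where an uncountable subfamily is selected. The point of Theorem \ref{mth: null} is that no index is discarded. In Section \ref{sec: LUR} we associate a staircase in $C_0([0,\omega_1))$ to every vector of $X$, and we choose the order so that the differences $\p_i-z_i$ detect every step of every staircase. Theorem \ref{mth: LUR} then follows by Troyanski's method.

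Section \ref{sec: scattered} deals with smooth norms and scattered compacta.

\begin{mainth}\label{mth: scattered} \leavevmode
\begin{enumerate}[\upshape(i)]
\item Assume \PFA. If $K$ is a scattered compact space of weight at most $\omega_1$, then $C(K)$ admits an equivalent $C^\infty$-smooth norm.
\item There is, in ZFC, a separable scattered compact space $K$ such that $C(K)$ admits no equivalent G\^ateaux smooth norm.
\end{enumerate}
\end{mainth}

Non-separable compacta as in (ii) are due to Haydon, see \cite{HayTrees}. Liu, Shen, and Smith \cite[Problem 4.1]{LSS} asked for a separable example in ZFC, both for Fr\'echet and for G\^ateaux smoothness. Their problem has a further clause on a ball covering property, which we do not address.

\section{Preliminaries}\label{sec: prelim}
Banach spaces are real and topological spaces are Hausdorff. A family $(\psi_i)_{i\in I}$ in $X^*$ is \emph{$w^*$-null} if $(\langle\psi_i,x\rangle)_{i\in I}\in c_0(I)$ for every $x\in X$. If $(\psi_i)_{i\in I}$ is bounded and is $w^*$-null on each piece of a partition $I=\bigcup_{n\in\omega}I_n$, then
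\begin{equation}\label{eq: T}
Tx(i)\coloneqq 2^{-n}\langle\psi_i,x\rangle\qquad (i\in I_n)
\end{equation}
defines a bounded operator $T\colon X\to c_0(I)$.

By a \emph{relation} we mean a subset of $(X^*)^n$, for some $n$. Closures of relations are taken in the product of the weak$^*$ topologies. A map $\sigma\colon X^*\to X^*$ acts on tuples coordinatewise, and $\sigma[R]$ is the image of the relation $R$. We put
$$R^\sharp\coloneqq\bigcup\big\{\overline{A}\colon A\subseteq R \text{ is countable}\big\}$$
and note that $(R^\sharp)^\sharp=R^\sharp$.

Fix a regular cardinal $\theta$ so large that $H(\theta)$ contains the objects under discussion and their power sets. A \emph{model} is a countable elementary submodel $N$ of $H(\theta)$ with $X\in N$. Every countable element of $N$ is a subset of $N$. If $R\in N$ is a relation, then $R^\sharp\in N$, and each point of $R^\sharp\cap N$ is in the closure of a countable subset of $R$ that belongs to $N$. Hence
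\begin{equation}\label{eq: sharp}
\overline{R^\sharp\cap N}=\overline{R\cap N}\subseteq R^\sharp.
\end{equation}

A partial order $\PP$ is \emph{proper} if the following holds for all large regular $\lambda$ and all countable elementary submodels $M$ of $H(\lambda)$ that contain $\PP$ and finitely many prescribed parameters: each $p\in\PP\cap M$ has an extension $p^*$ such that, for every dense open $\cD\in M$, every $r\leq p^*$ is compatible with a member of $\cD\cap M$. \PFA{} asserts that, given $\omega_1$ dense subsets of a proper partial order, some filter meets them all. See \cite[Chapter 31]{Jech} for this axiom and for the facts about it quoted in the Introduction.

We also need the following consequence of the Ellis--Numakura lemma, \cite[Theorem 1.59 and Corollary 2.6]{HS}.

\begin{fact}\label{fact: Ellis} Let $\Sigma$ be a non-empty compact space with an associative product such that $\sigma\mapsto\sigma\tau$ is continuous for each $\tau\in\Sigma$. Then there is an idempotent $P\in\Sigma$ such that $P\Sigma P$ is a group with identity $P$.
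\end{fact}

\section{Closing off and the mass of a functional}\label{sec: mass}
This section is in ZFC and the density of $X$ is arbitrary. Here and in Section \ref{sec: PFA} we fix a linearly ordered set $(I,\prec)$ and a bounded family $(\p_i)_{i\in I}$ in $X^*$, and we require all models to contain both. We write
$$C_i\coloneqq\overline{\{0\}\cup\{\p_k\colon k\prec i\}}.$$

\begin{definition} A \emph{mass projection} for a model $N$ is a linear projection $P$ on $X^*$ such that
\begin{enumerate}[(M1)]
\item $P[R]\subseteq\overline{R\cap N}$ for every relation $R\in N$;
\item for every $i\in I\setminus N$ there is $z\in C_i$ with $Pz=P\p_i$.
\end{enumerate}
\end{definition}

Applying (M1) to the sets $\{\p\colon r\leq\langle\p,x\rangle\leq r'\}$, with $r,r'$ rational, we get
\begin{equation}\label{eq: agree}
\langle P\p,x\rangle=\langle\p,x\rangle\qquad(\p\in X^*,\ x\in X\cap N).
\end{equation}
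The name comes from the situation studied in \cite{RS}.

\begin{example} Let $X=C_0([0,\omega_1))$ and $a\coloneqq N\cap\omega_1$. The measures that belong to $N$ live on $[0,a)$, and total mass is $w^*$-continuous on the measures that live on $[0,a]$. By (M1), $P\mu$ therefore lives on $[0,a]$ and has the same total mass as $\mu$. Together with \eqref{eq: agree}, this gives
$$P\mu=\mu\cut_{[0,a)}+\mu([a,\omega_1))\,\delta_a.$$
So $\ker P$ consists of the measures of total mass zero that vanish below the closure point $a$. These are the two properties obtained in \cite[Claims 3.2 and 3.3]{RS}.
\end{example}

In general there is no formula for $P$. A compactness argument, of the kind used to construct Hahn--Banach extension operators \cite{SY}, produces maps that satisfy (M1). Property (M2) comes from choosing among them an idempotent as in Fact \ref{fact: Ellis}.

\begin{theorem}\label{th: mass} Every model has a mass projection.
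\end{theorem}

\begin{proof} Fix a model $N$. We first isolate the compactness argument, which is needed twice.

\begin{claim}\label{claim: glue} Let $N'\supseteq N$ be a model, let $L\subseteq X^*$, and let $C\subseteq X^*$ be $w^*$-closed. Suppose that for every relation $R\in N$ and every $(\chi_1,\dots,\chi_n)\in R$ there is $(\chi'_1,\dots,\chi'_n)\in R\cap N'$ such that $\chi'_l\in C$ whenever $\chi_l\in L$. Then there is $\tau\colon X^*\to X^*$ with $\tau[L]\subseteq C$ and $\tau[R]\subseteq\overline{R\cap N'}$ for every relation $R\in N$.
\end{claim}
\begin{proof}[Proof of Claim \ref{claim: glue}]\renewcommand\qedsymbol{$\square$}
We look for $\tau$ in the compact space $\prod_{\chi\in X^*}\lceil\|\chi\|\rceil B_{X^*}$. Each requirement $\tau\chi\in C$, for $\chi\in L$, defines a closed set. So does each requirement $\tau\vec\chi\in\overline{R\cap N'}$, for $\vec\chi\in R\in N$.

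Take finitely many requirements and let $\chi_1,\dots,\chi_n$ be the distinct functionals that occur in them. Consider the set of tuples $(\chi'_1,\dots,\chi'_n)$ such that $\|\chi'_l\|\leq\lceil\|\chi_l\|\rceil$ and the finitely many memberships $\vec\chi\in R$ remain true when each $\chi_l$ is replaced by $\chi'_l$. This relation is defined from integers and finitely many relations in $N$, so it belongs to $N$, and it contains $(\chi_1,\dots,\chi_n)$. Take a tuple in it as in the hypothesis. The map that sends each $\chi_l$ to $\chi'_l$, and all other functionals to $0$, meets the given requirements. The claim follows by compactness.
\end{proof}

Let $\Sigma$ be the set of all maps $\sigma\colon X^*\to X^*$ such that $\sigma[R]\subseteq\overline{R\cap N}$ for every relation $R\in N$. It is non-empty, by elementarity and Claim \ref{claim: glue} with $N'=N$ and $L=\emptyset$. Every $\sigma\in\Sigma$ preserves the graph of addition and the balls $rB_{X^*}$ with $r$ rational, so it is a linear operator of norm at most one. Thus $\Sigma$ is a closed subset of $\prod_{\chi\in X^*}\|\chi\|B_{X^*}$, and it is compact. Moreover, \eqref{eq: sharp} shows that
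\begin{equation}\label{eq: absorb}\tag{$\dagger$}
\sigma\in\Sigma \ \text{ and }\ \tau[R]\subseteq R^\sharp \text{ for all relations } R\in N\quad\implies\quad\sigma\tau\in\Sigma.
\end{equation}
In particular, $\Sigma$ is closed under composition. The maps $\sigma\mapsto\sigma\tau$ are continuous in the product topology, so Fact \ref{fact: Ellis} yields a projection $P\in\Sigma$ such that $P\Sigma P$ is a group. It satisfies (M1) by definition.

To prove (M2), fix $i\in I\setminus N$. For $S\subseteq I$ put $\Phi(S)\coloneqq\{\p_k\colon k\in S\}^\sharp$, and let
$$L\coloneqq\bigcap\{\Phi(S)\colon S\in N,\ i\in S\subseteq I\}.$$
Then $\p_i\in L$. Also, $\sigma[L]\subseteq L$ for all $\sigma\in\Sigma$, because $\sigma[\Phi(S)]\subseteq\Phi(S)^\sharp=\Phi(S)$ when $S\in N$.

\begin{claim}\label{claim: move} There is $\tau\colon X^*\to X^*$ such that $\tau[L]\subseteq C_i$ and $\tau[R]\subseteq R^\sharp$ for every relation $R\in N$.
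\end{claim}
\begin{proof}[Proof of Claim \ref{claim: move}]\renewcommand\qedsymbol{$\square$}
Take a model $N'\supseteq N\cup\{i\}$. Since $\overline{R\cap N'}\subseteq R^\sharp$, it is enough to check the hypothesis of Claim \ref{claim: glue} with $C=C_i$. Let $(\chi_1,\dots,\chi_n)\in R\in N$ and put $J\coloneqq\{l\colon\chi_l\in L\}$. Call a set $A\subseteq X^*$ \emph{sufficient} if $R$ contains a tuple whose entries with index in $J$ lie in $A$. Every superset of $L$ is sufficient. We only have to show that $C_i$ is sufficient, since a witness then exists in $N'$ by elementarity.

The set $S\coloneqq\{j\in I\colon C_j\text{ is not sufficient}\}$ belongs to $N$. Assume that $i\in S$. If $j\in I\cap N$ and $i\prec j$, then $L\subseteq\Phi(\{k\colon k\prec j\})\subseteq C_j$, so $j\notin S$. As $i\notin N$, it follows that all elements of $S\cap N$ precede $i$. Hence, by \eqref{eq: sharp} and elementarity,
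$$\Phi(S)\cap N\subseteq\overline{\{\p_k\colon k\in S\cap N\}}\subseteq C_i.$$
Now $\Phi(S)$ contains $L$, so it is sufficient. It belongs to $N$, so $\Phi(S)\cap N$ is sufficient as well. Therefore $C_i$ is sufficient, contrary to $i\in S$.
\end{proof}

Let $\tau$ be as in Claim \ref{claim: move}. By \eqref{eq: absorb} we have $P\tau\in\Sigma$, so $P\tau P=P(P\tau)P$ has an inverse $\rho$ in the group $P\Sigma P$. Set $z\coloneqq\tau\rho\p_i$. Since $\rho\p_i\in L$, we have $z\in C_i$. Since $\rho=P\rho$, we have $Pz=P\tau P\rho\p_i=P\p_i$. This proves (M2).
\end{proof}

We shall have to handle several models at once. Say that a finite tuple $\vec\psi$ of functionals is \emph{massless over $N$} if $0\in\overline{R\cap N}$ for every relation $R\in N$ that contains $\vec\psi$. The empty tuple is massless. By (M1), so is every tuple whose entries lie in the kernel of one mass projection for $N$.

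\begin{lemma}\label{lem: concat} Let $N\subseteq N'$ be models. If $\vec\psi\in N'$ is massless over $N$ and $\vec\chi$ is massless over $N'$, then $(\vec\psi,\vec\chi)$ is massless over $N$.
\end{lemma}
\begin{proof} Let $(\vec\psi,\vec\chi)\in R\in N$. For tuples $u$ of the same length as $\vec\psi$, put $R_u\coloneqq\{v\colon (u,v)\in R\}$, and let $R'\coloneqq\{u\colon 0\in(R_u)^\sharp\}$. Then $R'\in N$. Since $\vec\chi\in R_{\vec\psi}\in N'$, we have $\vec\psi\in R'$, and so $0\in\overline{R'\cap N}$. If $u\in R'\cap N$, then $R_u\in N$ and \eqref{eq: sharp} gives $0\in\overline{R_u\cap N}$. Thus $(u,0)\in\overline{R\cap N}$ for all such $u$, and therefore $(0,0)\in\overline{R\cap N}$.
\end{proof}

\section{\texorpdfstring{Weak$^*$}{Weak*} null families and the Proper Forcing Axiom}\label{sec: PFA}
We now prove Theorem \ref{mth: null}. The partial order follows Todor\v{c}evi\'c's method of models as side conditions, \cite[Chapter 8]{TodPart}. Closures of countable sets play a similar role in Balogh's solution of the Moore--Mr\'owka problem, \cite{Balogh}.

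\begin{proof}[Proof of Theorem \ref{mth: null}] Fix a dense $\mathbb{Q}$-linear subspace $D$ of $X$ with $|D|\leq\omega_1$. A \emph{marked model} is a pair $(N,P)$, where $N$ is a model and $P$ is a mass projection for $N$. Let $\PP$ be the set of triples $p=(\cN_p,w_p,E_p)$ with the following properties.
\begin{enumerate}[(P1)]
\item $\cN_p$ is a finite set of marked models. If $(N,P)$ and $(N',P')$ are distinct members, then $(N,P)\in N'$ or $(N',P')\in N$. In particular, the models of $p$ form a chain under inclusion.
\item $w_p$ is a function on a finite set $a_p\subseteq I$, with values $w_p(i)=(\psi_i^p,n_i^p)\in(\p_i-C_i)\times\omega$.
\item If $i\in a_p$, then $\psi_i^p$ belongs to each model of $p$ that contains $i$. If some model of $p$ omits $i$, and $(N,P)\in\cN_p$ is the largest one that does, then $P\psi_i^p=0$.
\item $E_p$ is a finite subset of $D\times\omega$.
\end{enumerate}
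We let $q\leq p$ if $\cN_q\supseteq\cN_p$, $w_q\supseteq w_p$, $E_q\supseteq E_p$, and
\begin{equation}\label{eq: promise}
i\in a_q\setminus a_p\ \text{ and }\ (x,n_i^q)\in E_p\quad\implies\quad|\langle\psi_i^q,x\rangle|<1.
\end{equation}
This is a partial order. For every $(x,n)\in D\times\omega$ the set $\{p\colon(x,n)\in E_p\}$ is dense, because $E_p$ can be enlarged freely.

\begin{claim}\label{claim: dense} For every $i\in I$, the set $\{p\colon i\in a_p\}$ is dense.
\end{claim}
\begin{proof}[Proof of Claim \ref{claim: dense}]\renewcommand\qedsymbol{$\square$}
Let $i\notin a_p$. If no model of $p$ omits $i$, take $\psi\coloneqq\p_i$. Otherwise let $(N,P)\in\cN_p$ be the largest one with $i\notin N$. By (M2) there is $\psi\in(\p_i-C_i)\cap\ker P$. If $p$ has a model above $N$, the least such model contains $P$ and $i$, and we choose $\psi$ inside it. In either case, extend $w_p$ by $i\mapsto(\psi,n)$, where $n$ does not occur in $E_p$.
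\end{proof}

\begin{claim}\label{claim: proper} $\PP$ is proper.
\end{claim}
\begin{proof}[Proof of Claim \ref{claim: proper}]\renewcommand\qedsymbol{$\square$}
Let $M$ be a countable elementary submodel of a large $H(\lambda)$ that contains $\PP$, $\theta$, and all the data, and let $p\in\PP\cap M$. Then $N_0\coloneqq M\cap H(\theta)$ is a model and $p\in N_0$. By Theorem \ref{th: mass}, $N_0$ has a mass projection $P_0$. Adding $(N_0,P_0)$ to $\cN_p$ gives a condition $p^*\leq p$.

Let $\cD\in M$ be dense open and let $r\leq p^*$. We may assume that $r\in\cD$. The members of $\cN_r$ below $(N_0,P_0)$ are in $M$; list the others increasingly as $(N_0,P_0),\dots,(N_k,P_k)$. Both $\cN\coloneqq\cN_r\cap M$ and $w\coloneqq w_r\cut(a_r\cap M)$ belong to $M$, the latter by (P3).

For $l\leq k$, let $\vec\psi^{\,l}$ list the functionals $\psi_i^r$ over those $i\in a_r$ for which $N_l$ is the largest model of $r$ that omits $i$. By (P3), its entries are in $\ker P_l$, and $\vec\psi^{\,l}\in N_{l+1}$ if $l<k$. Lemma \ref{lem: concat} and downward induction on $l$ show that $\vec\psi\coloneqq(\vec\psi^{\,0},\dots,\vec\psi^{\,k})$ is massless over $N_0$. Its length is $m\coloneqq|a_r\setminus M|$.

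Let $R$ be the set of all tuples $(\psi^q_{i_1},\dots,\psi^q_{i_m})$, where $q\in\cD$, $\cN_q\supseteq\cN$, $w_q\supseteq w$, and $i_1,\dots,i_m$ is an injective enumeration of $a_q\setminus\operatorname{dom}w$. Then $R\in N_0$, and $r$ witnesses that $\vec\psi\in R$. Hence $0\in\overline{R\cap N_0}$. As $E_r$ is finite, some tuple in $R\cap N_0$ has all its entries of absolute value less than $1$ at all vectors that occur in $E_r$. By elementarity, this tuple comes from a condition $q\in\cD\cap M$. Put
$$s\coloneqq(\cN_q\cup\cN_r,\ w_q\cup w_r,\ E_q\cup E_r).$$

We check that $s\in\PP$. Property (P1) holds because $\cN\subseteq\cN_q\subseteq N_0$. The union $w_q\cup w_r$ is a function because $a_q\subseteq M$ and $w_q\supseteq w$. If $i\in a_q$, then $i$ and $\psi_i^q$ belong to $N_0,\dots,N_k$, so (P3) for $i$ is inherited from $q$. If $i\in a_r\setminus M$, then all models of $q$ are contained in $N_0$, which omits $i$, so (P3) for $i$ is inherited from $r$.

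The choice of $q$ gives $s\leq r$. Finally, if $i\in a_s\setminus a_q$, then $\psi_i^r\in\ker P_l$ for some $l$. By \eqref{eq: agree} it vanishes on $X\cap N_0$, and so on all vectors that occur in $E_q$. Thus $s\leq q$.
\end{proof}

By \PFA, there is a filter $G\subseteq\PP$ that meets the at most $\omega_1$ dense sets considered above. The union of the functions $w_p$, for $p\in G$, is a function $i\mapsto(\psi_i,n_i)$ defined on the whole of $I$. Set $z_i\coloneqq\p_i-\psi_i\in C_i$ and $I_n\coloneqq\{i\colon n_i=n\}$.

Given $(x,n)\in D\times\omega$, take $p\in G$ with $(x,n)\in E_p$. Since $G$ is a filter, \eqref{eq: promise} gives $|\langle\psi_i,x\rangle|<1$ for all $i\in I_n\setminus a_p$. The same applies to every integer multiple of $x$, so $(\langle\psi_i,x\rangle)_{i\in I_n}\in c_0(I_n)$. The family $(\psi_i)_{i\in I}$ is bounded and $D$ is dense, so this holds for every $x\in X$.
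\end{proof}

\section{Staircases and LUR norms}\label{sec: LUR}
To deduce Theorem \ref{mth: LUR} we need a criterion for LUR renormability. It is a known form of Troyanski's argument \cite{Tro} and is covered by the transfer techniques of \cite{MOTV}. We include a proof in order to keep track of lower semicontinuity. It uses Day's norm $\|\cdot\|_d$ on $c_0(\Gamma)$, an equivalent LUR norm that is lower semicontinuous for coordinatewise convergence, \cite[Section II.7]{DGZ}.

\begin{lemma}\label{lem: LUR} Let $\Gamma$ be an infinite set, $T\colon X\to c_0(\Gamma)$ a bounded operator, and $(Y_i)_{i\in\Gamma}$ a family of separable subspaces of $X$ such that
\begin{equation}\label{eq: recover}
x\in\overline{\Span}\bigcup\{Y_i\colon Tx(i)\neq0\}\qquad(x\in X).
\end{equation}
Then $T$ is injective and $X$ has an equivalent LUR norm. If $X=C(K)$ and the coordinates of $T$ are finitely supported measures, this norm can be taken pointwise lower semicontinuous.
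\end{lemma}

\begin{proof} Injectivity is immediate from \eqref{eq: recover}. For each finite $A\subseteq\Gamma$, choose finite-dimensional subspaces $F_{A,1}\subseteq F_{A,2}\subseteq\dots$ whose union is dense in $\Span\bigcup_{i\in A}Y_i$. For $n,k,l\geq1$, define seminorms by
$$f_A(x)^2\coloneqq\sum_{i\in A}|Tx(i)|^2,\qquad g_{A,k}(x)\coloneqq\dist(x,F_{A,k}),\qquad h_{n,k,l}^2\coloneqq\sup_{|A|=n}\Big(f_A^2+\frac1l\,g_{A,k}^2\Big).$$
Since $h_{n,k,l}(x)^2\leq(n\|T\|^2+1)\|x\|^2$, the formula
$$\nn{x}^2\coloneqq\|x\|^2+\|Tx\|_d^2+\sum_{n,k,l\geq1}2^{-n-k-l}h_{n,k,l}(x)^2$$
defines an equivalent norm.

Given $x$, a sequence $(x_m)$, and a seminorm $f$, write $Q_m(f)\coloneqq2f(x)^2+2f(x_m)^2-f(x+x_m)^2$. Note that $Q_m(f)\geq(f(x)-f(x_m))^2$. Suppose that $Q_m(\nn{\cdot})\to0$; we may assume that $x\neq0$. Then $(x_m)$ is bounded and $Q_m$ tends to zero on each seminorm in the sum. In particular, $Tx_m\to Tx$.

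Let $\e>0$. By \eqref{eq: recover}, there are $t>0$ and $k$ such that $A\coloneqq\{i\colon|Tx(i)|\geq t\}$ is non-empty and $g_{A,k}(x)<\e$. Put $n\coloneqq|A|$. Since $\sup_{i\notin A}|Tx(i)|<t$ and $Tx_m\to Tx$, there is $\eta>0$ such that, for all large $m$,
$$f_B(y)^2\leq f_A(y)^2-\eta\qquad\big(|B|=n,\ B\neq A,\ y\in\{x,x_m,x+x_m\}\big).$$
Fix $l$ so large that $\|y\|^2/l<\eta$ for all these $y$. Then the supremum that defines $h_{n,k,l}(y)$ is attained at $A$, and so
$$Q_m(h_{n,k,l})=Q_m(f_A)+\frac1l\,Q_m(g_{A,k})$$
for large $m$. It follows that $g_{A,k}(x_m)\to g_{A,k}(x)<\e$. As $\e$ was arbitrary, the bounded sequence $(x_m)$ is relatively norm compact. Each of its cluster points $x'$ satisfies $Tx'=Tx$, whence $x_m\to x$.

For the last assertion, observe that
$$\{x\in B_X\colon g_{A,k}(x)\leq c\}=B_X\cap\big((1+c)B_{F_{A,k}}+cB_X\big)$$
is pointwise closed, because the sum of a compact set and a closed set is closed. Hence every term in the definition of $\nn{\cdot}$ is pointwise lower semicontinuous on $B_X$. The new unit ball is contained in $B_X$, so it is pointwise closed.
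\end{proof}

\begin{proof}[Proof of Theorem \ref{mth: LUR}] Let $\{x_\beta\}_{\beta<\omega_1}$ be dense in $X$ and put $X_0\coloneqq\{0\}$. For $1\leq\alpha<\omega_1$, let $X_\alpha$ be the closed linear span of $\{x_\beta\}_{\beta<\alpha}$, and let $W\coloneqq B_{X^*}$. If $X=C(K)$, let instead $X_\alpha$ be the closed unital algebra generated by $\{x_\beta\}_{\beta<\alpha}$, and let
$$W\coloneqq\{a\delta_s+b\delta_t\colon s,t\in K,\ |a|+|b|\leq1\}.$$
In both cases $(X_\alpha)_{\alpha<\omega_1}$ is an increasing chain of separable subspaces with union $X$, and $\bigcup_{\beta<\alpha}X_\beta$ is dense in $X_\alpha$ when $\alpha$ is a limit ordinal. The sets $W_\alpha\coloneqq W\cap X_\alpha^\perp$ are $w^*$-compact and symmetric, and they contain $0$. They decrease with $\alpha$, and $W_\alpha=\bigcap_{\beta<\alpha}W_\beta$ at limits.

Define the \emph{staircase} of $x\in X$ by
$$s_x(\alpha)\coloneqq\max\{\langle\p,x\rangle\colon\p\in W_\alpha\}\qquad(\alpha<\omega_1).$$
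It is non-negative and non-increasing, and it is continuous by compactness. By the Hahn--Banach theorem, or by the Stone--Weierstrass theorem in the second case, $s_x(\alpha)=0$ exactly when $x\in X_\alpha$. Say that $\gamma$ is a \emph{step} of $x$ if $s_x(\gamma)>s_x(\gamma+1)$. Since $s_x$ is eventually zero, the ordinal $\beta\coloneqq\sup\{\gamma+1\colon\gamma\text{ is a step of }x\}$ is countable. By continuity $s_x$ is constant on $[\beta,\omega_1)$, so it vanishes there. Thus $x\in X_\beta$, that is,
\begin{equation}\label{eq: steps}
x\in\overline{\Span}\bigcup\{X_{\gamma+1}\colon\gamma\text{ is a step of }x\}.
\end{equation}

Each $(W_\gamma,w^*)$ has weight at most $\omega_1$, so it has a dense subset $\{\p_{\gamma,\xi}\}_{\xi<\omega_1}$. Order $I\coloneqq\omega_1\times\omega_1$ by
$$(\gamma',\xi')\prec(\gamma,\xi)\quad\iff\quad\gamma'>\gamma,\ \text{ or }\ \gamma'=\gamma\text{ and }\xi'<\xi.$$
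Apply Theorem \ref{mth: null}, put $\psi_{\gamma,\xi}\coloneqq\p_{\gamma,\xi}-z_{\gamma,\xi}\in W-W$, and let $T\colon X\to c_0(I)$ be the operator in \eqref{eq: T}.

Let $\gamma$ be a step of $x$. By density, there is a least $\xi$ such that $\langle\p_{\gamma,\xi},x\rangle>s_x(\gamma+1)$. Every functional whose index precedes $(\gamma,\xi)$ has value at most $s_x(\gamma+1)$ at $x$, either because it lies in $W_{\gamma+1}$ or by minimality of $\xi$. The same bound holds for $0$, and hence for $z_{\gamma,\xi}$. Therefore $Tx(\gamma,\xi)>0$.

In view of \eqref{eq: steps}, condition \eqref{eq: recover} holds with $Y_{\gamma,\xi}\coloneqq X_{\gamma+1}$. Lemma \ref{lem: LUR} now gives all the assertions.
\end{proof}

\begin{remark} The operator $T$ detects every step, but it need not control the height of a staircase. In fact, the proof of \cite[Theorem A]{RS} only needs the biorthogonal functionals to form a $w^*$-null family. So, if $X$ contains $C([0,\omega_1])$, the coordinates of $T$ cannot span a norming subspace.
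\end{remark}

We record two consequences. In a space with an LUR renorming, the weak and the norm topologies have the same Borel sets, \cite{Edgar}. If $C(K)$ has a pointwise lower semicontinuous LUR renorming, then $K$ has the \emph{Namioka property}, \cite{DG}. This means that, for every Baire space $B$, each separately continuous real function on $B\times K$ is continuous at all points of $B_0\times K$, for some dense $G_\delta$ set $B_0\subseteq B$.

\begin{corollary}[\PFA] The weak and the norm Borel sets coincide in every Banach space of density less than $\cc$. Every compact space of weight less than $\cc$ has the Namioka property.
\end{corollary}

\section{Scattered compacta and smooth norms}\label{sec: scattered}
A bounded linear operator $T\colon C(K)\to c_0(K)$ is a \emph{Talagrand operator} if for every $f\neq0$ there is $t\in K$ with $|f(t)|=\|f\|_\infty$ and $Tf(t)\neq0$. Haydon \cite{HaySmooth} proved that $C(K)$ has an equivalent $C^\infty$-smooth norm whenever such an operator exists. We obtain one from Theorem \ref{mth: null} with a different order.

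\begin{proof}[Proof of Theorem \ref{mth: scattered}(i)] The cardinality of an infinite scattered space is at most its weight, so $|K|\leq\omega_1$. Take a linear order $\prec$ on $K$ in which points of larger Cantor--Bendixson rank come first. If $t$ has rank $\alpha$, then $\{s\colon s\prec t\}$ lies between the derived sets $K^{(\alpha+1)}$ and $K^{(\alpha)}$, so it is closed. By compactness, the rank attains a maximum on each non-empty closed set, and it does so at finitely many points. Hence each such set has a $\prec$-least element.

Apply Theorem \ref{mth: null} to $(\delta_t)_{t\in K}$. We get $z_t\in\{0\}\cup\{\delta_s\colon s\prec t\}$ and an operator $T$ as in \eqref{eq: T}, with $\psi_t=\delta_t-z_t$. If $f\neq0$ and $t$ is the least point where $|f|$ attains its maximum, then $|\langle z_t,f\rangle|<|f(t)|$. So $Tf(t)\neq0$, and $T$ is a Talagrand operator.
\end{proof}

The example for (ii) is built by van Douwen's method of refining a metrisable topology \cite{vD}. We combine it with the maximisation argument that is customary in negative renorming results, see \cite[Section II.7]{DGZ}. As in \cite{RS}, the test functions are staircases, and the contradiction comes from the mass at their limit points.

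\begin{proof}[Proof of Theorem \ref{mth: scattered}(ii)] Let $\Delta$ be the Cantor set, with a metric of diameter one, and let $Q$ be a countable dense subset. We construct increasing spaces $L_\alpha\subseteq Q\cup(\alpha\times\{0,1\})$, for $\alpha\leq\cc$, with compatible continuous maps $\pi\colon L_\alpha\to\Delta$. Each $L_\alpha$ will be an open subspace of the later ones, $Q$ will be dense in it, and each of its points will have a countable compact open neighbourhood. We start from the discrete space $L_0\coloneqq Q$ and the inclusion map, and we take unions at limit stages.

A \emph{scheme} in $L_\alpha$ is a family $(V_s,B_s)_{s\in2^{<\omega}}$ with the following properties: $V_s$ is a non-empty clopen subset of $\Delta$ of diameter at most $2^{-|s|}$; $B_s$ is a non-empty compact open subset of $\pi^{-1}(V_s)$; and $V_{s0}$, $V_{s1}$ are disjoint subsets of $V_s\setminus\pi(B_s)$. The sets $B_s$ are countable subsets of $Q\cup(\cc\times\{0,1\})$, so there are only $\cc$ candidates for a scheme. List them in type $\cc$, each one cofinally often.

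If the $\alpha$-th candidate is not a scheme in $L_\alpha$, let $L_{\alpha+1}\coloneqq L_\alpha$. Otherwise, as $|L_\alpha|<\cc$, there is $b\in2^\omega$ such that the unique point $x$ of $\bigcap_nV_{b\cut n}$ is not in $\pi(L_\alpha)$. We \emph{complete} the branch $b$ by adding two points $p_j\coloneqq(\alpha,j)$, for $j=0,1$, with $\pi(p_j)\coloneqq x$ and with basic neighbourhoods
$$\{p_j\}\cup\bigcup\{B_{b\cut n}\colon n\geq m,\ n\equiv j\ (\mathrm{mod}\ 2)\}\qquad(m\in\omega).$$
These sets are countable and compact, and $\pi$ remains continuous. The new points have disjoint neighbourhoods, and $\pi$ separates them from the old ones. So $L_{\alpha+1}$ is Hausdorff and has the required properties.

Put $L\coloneqq L_\cc$. It is separable, and it is scattered because countable compact spaces are. The same is then true of its one-point compactification $K$. Since $\cc$ has uncountable cofinality, every scheme in $L$ is a scheme in $L_\alpha$ for all large $\alpha<\cc$, so it has a completed branch.

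Suppose that $\nn{\cdot}$ is an equivalent G\^ateaux smooth norm on the subspace $C_0(L)$ of $C(K)$. Consider the pairs $(c,t)$, where $t\in(0,1)$ is rational and $c=(c_k)_{k\in\omega}$ is a sequence of rationals in $[0,1]$ that is eventually equal to $1$. Assign such a pair to each $n\in\omega$, so that every pair is used for infinitely many even and infinitely many odd $n$.

We define a scheme in $L$, starting from $V_\emptyset\coloneqq\Delta$. Let $|s|=n$, let $(c,t)$ be the pair assigned to $n$, and put
$$v_s\coloneqq\sum_{k<n}c_k\bone_{B_{s\cut k}}+t\sum_{\substack{k<n\\ n-k\text{ even}}}\bone_{B_{s\cut k}}.$$
Among the non-empty compact open sets $B\subseteq\pi^{-1}(V_s)$, choose $B_s$ so that $\nn{v_s+(1+t)\bone_B}$ is within $2^{-n}$ of its supremum. Let the measure $\mu_s$ be a supporting functional of $\nn{\cdot}$ at $v_s+(1+t)\bone_{B_s}$. The compact set $\pi(B_s)$ is countable, and only countably many fibres of $\pi$ have positive $|\mu_s|$-measure. So we can choose $V_{s0}$ and $V_{s1}$ as in the definition of a scheme, and such that their preimages have $|\mu_s|$-measure at most $2^{-n}$.

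Let $b$ be a completed branch of this scheme, with limit points $p_0$ and $p_1$, and write $B_n\coloneqq B_{b\cut n}$. Let $u_n$ be the indicator function of $\{p_0,p_1\}\cup\bigcup_{k\geq n}B_k$, and let $h_j$ be that of $\{p_j\}\cup\bigcup\{B_k\colon k\equiv j\ (\mathrm{mod}\ 2)\}$. Our staircases are the elements of the closed convex hull $Z$ of $\{u_n\}_{n\in\omega}$. They take values in $[0,1]$ and equal $1$ at $p_0$ and $p_1$.

\begin{claim}\label{claim: no mass} If $y\in Z$ and $\mu$ is the derivative of $\nn{\cdot}$ at $y$, then $\mu(\{p_0,p_1\})\leq0$.
\end{claim}
\begin{proof}[Proof of Claim \ref{claim: no mass}]\renewcommand\qedsymbol{$\square$}
Fix $j\in\{0,1\}$ and a rational $t\in(0,1)$. Assume first that $y$ is a rational convex combination of the functions $u_n$, and let $c_k$ be its value on $B_k$. Take $n\equiv j\ (\mathrm{mod}\ 2)$ to which $(c,t)$ is assigned, so large that $c_k=1$ for $k\geq n$, and put $s\coloneqq b\cut n$. The functions $y+th_j$ and $v_s+(1+t)\bone_{B_n}$ differ by at most $2$, and only on $\pi^{-1}(V_{b\cut(n+1)})$. Moreover, the support of $u_n$ was a competitor in the choice of $B_s$. Hence
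\begin{align*}
\nn{y+th_j}\geq\langle\mu_s,y+th_j\rangle&\geq\nn{v_s+(1+t)\bone_{B_n}}-2\cdot2^{-n}\\
&\geq\nn{v_s+(1+t)u_n}-3\cdot2^{-n}.
\end{align*}
Since $v_s+(1+t)u_n=y+th_j+th_{1-j}u_n$, we obtain
$$\nn{y+th_j}\geq\liminf_{n\to\infty}\nn{y+th_j+th_{1-j}u_n}.$$
Both sides are Lipschitz functions of $y$, so this inequality holds for all $y\in Z$. Estimating its right-hand side from below with $\mu$, we get
$$\nn{y+th_j}\geq\nn{y}+t\langle\mu,h_j\rangle+t\mu(\{p_{1-j}\}).$$
Subtracting $\nn{y}$, dividing by $t$, and letting $t\to0$ gives $\mu(\{p_{1-j}\})\leq0$.
\end{proof}

Finally, let $\kappa\coloneqq\inf\{\nn{y}\colon y\in Z\}>0$. By Ekeland's variational principle, there is $y\in Z$ such that $\nn{y'}\geq\nn{y}-\frac\kappa2\|y'-y\|_\infty$ for all $y'\in Z$. Let $\mu$ be the derivative of the norm at $y$. Differentiating along the segment from $y$ to $u_n$, we get
$$\langle\mu,u_n\rangle\geq\langle\mu,y\rangle-\frac\kappa2\geq\frac\kappa2\qquad(n\in\omega).$$
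Letting $n\to\infty$ yields $\mu(\{p_0,p_1\})\geq\kappa/2$, which contradicts Claim \ref{claim: no mass}.
\end{proof}

The compact space just constructed has weight at most $\cc$. By Theorem \ref{mth: scattered}(i), under \PFA{} there is no such example of smaller weight. We end with a question on the axiom, which was used only in the proof of Theorem \ref{mth: null}.

\begin{problem} Does Martin's Axiom for $\omega_1$ dense sets imply that every Banach space of density $\omega_1$ has an equivalent LUR norm? Is this conclusion consistent relative to ZFC alone?
\end{problem}

\end{document}
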